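\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Tight Pass Lower Bounds for Linear Programming\\ and Chebyshev Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a layered construction of linear programs that are hard for multi-pass streaming algorithms. With it we show that deciding the feasibility of $N$ inequalities in $d$ variables, with $O(\log N)$-bit coefficients and $s$ bits of memory, takes $\Omega(d\log N/\log s)$ passes whenever $d\log N\le s\le N/(18d^4)$. The lower bound of [Assadi, Karpov and Zhang, PODS 2019] does not grow with $d$. Ours matches their algorithm up to a constant factor, which settles the pass complexity of low-dimensional linear programming. A variant of the construction shows that $\kappa$-approximate $\ell_\infty$ regression in polynomial space takes $\tilde\Omega((d/\kappa^2)^{1/3})$ passes, and we match this up to logarithmic factors for all $\kappa\ge 12$. Hence the exponent $1/3$ attained by width reduction methods is optimal among all streaming algorithms. The layering is adapted from the lower bound for parallel submodular minimization of [Chakrabarty, Graur, Jiang and Sidford, FOCS 2022].
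\end{abstract}

\section{Introduction}

A linear program (LP) asks to optimize a linear function of $x\in\R^d$ subject to $N$ constraints $\ip{a_i}{x}\le\beta_i$. It is \emph{low-dimensional} when $N$ is much larger than $d$. Such programs arise in linear classification, robust regression and computational geometry, with one constraint for each data point.

When the data do not fit in memory, an algorithm has to scan them repeatedly, and the number of scans is its main cost. In the \emph{multi-pass streaming model}, the algorithm reads the constraints in a fixed order $p$ times and keeps $s$ bits of memory. Chan and Chen \cite{CC07} solved LPs of fixed dimension in $O(r^{d-1})$ passes with about $N^{1/r}$ space. Assadi, Karpov and Zhang \cite{AKZ19} adapted Clarkson's reweighting method \cite{C95} to obtain $O(dr)$ passes with $N^{1/r}\poly(d,\log N)$ space. That is $O(d\log N/\log s)$ passes once $s$ exceeds a fixed polynomial in $d\log N$.

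The known lower bounds \cite{CC07,GM08,AKZ19} are all proved in constant dimension. The bound of \cite{AKZ19} gives $\Omega(\log N/\log s)$ passes in the plane, so it is tight for constant $d$ and leaves a gap of a factor $d$ in general. To our knowledge, no lower bound growing with $d$ was known for algorithms that may use an arbitrary polynomial amount of space. For example, with $N=d^{100}$ and $s=d^{10}$, the answer could have been anywhere between a constant and $O(d)$.

A similar gap exists for approximation. The basic case is $\ell_\infty$ (Chebyshev) regression, which asks for $\OPT:=\min_x\|Ax-\beta\|_\infty$ with $A\in\R^{N\times d}$. One pass and polynomial space give an $O(\sqrt{d\log N})$-approximation \cite{WY22}. For a constant factor, the width reduction technique of \cite{CKM+11,CMMP13} uses $\tilde O(N^{1/3})$ weighted least squares problems, and \cite{JLS22} improved this to $\tilde O(d^{1/3})$.\footnote{The notation $\tilde O,\tilde\Omega,\tilde\Theta$ hides factors polynomial in $\log N$.} Each such problem can be solved in one pass. We know of no earlier result that excludes a streaming algorithm with polylogarithmically many passes.

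\subsection{Our Results}

We close both gaps. All lower bounds apply to randomized algorithms with error $1/3$, and all input coefficients are integers of absolute value at most $N^4$.

\begin{theorem}[Pass lower bound for linear programming]\label{thm:lp}
Let $d\ge6$ and $d\log N\le s\le N/(18d^4)$. Every algorithm that decides the feasibility of $N$ inequalities in $d$ variables with $s$ bits of memory makes at least $\frac{d\log N}{130\log s}$ passes.
\end{theorem}

Together with \cite{AKZ19}, this shows that for an absolute constant $C$, the pass complexity is $\Theta(d\log N/\log s)$ throughout the range $(d\log N)^C\le s\le N/(18d^4)$. At the upper end of this range we have a more explicit statement: with fewer than about $d/4$ passes, the space must be nearly linear in $N$.

\begin{theorem}[Few passes require nearly linear space]\label{thm:few}
Let $d\ge4$ and $\log N\le s\le N/(18d^4)$. Every algorithm for the same problem with $s$ bits of memory makes at least $(d-1)/4$ passes.
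\end{theorem}

For regression, a \emph{$\kappa$-approximation} is a number in $[\OPT,\kappa\cdot\OPT]$.

\begin{theorem}[Pass lower bound for regression]\label{thm:reg}
Let $\kappa\ge1$ and $d\le s\le N^{1/12}$. Every algorithm that computes a $\kappa$-approximation for $\ell_\infty$ regression with $s$ bits of memory makes $\Omega\big((d/(\kappa^2\log s))^{1/3}\big)$ passes, even if all entries of $A$ and $\beta$ lie in $\{-1,0,1\}$.
\end{theorem}

\begin{theorem}[Matching algorithm for regression]\label{thm:alg}
For every $\kappa\ge12$, a deterministic algorithm with $\poly(d,\log N)$ bits of memory finds $x$ with $\|Ax-\beta\|_\infty\le\kappa\cdot\OPT$, and its value, in $O\big((1+(d/\kappa^2)^{1/3})\log^2N\big)$ passes.
\end{theorem}

Thus constant-factor regression in polynomial space takes $\tilde\Theta(d^{1/3})$ passes. In particular, the exponent in \cite{JLS22} cannot be improved by any reweighted least squares method that computes the weight of a row from that row and $\poly(d)$ bits of global state.

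The three lower bounds are the main contribution. They hold already for two parties who split the constraints and exchange $s$-bit messages, with two messages in place of each pass. Theorem~\ref{thm:alg} adapts known techniques \cite{CKM+11,CMMP13,JLS22,WY22}, and we include it to show tightness in the same model.

\subsection{Our Techniques}

We reduce from pointer chasing. Two players hold tables $F_1,\dots,F_k$, owned alternately, and want the end of the walk $c_j=F_j(c_{j-1})$. If the tables are much larger than the messages, this takes about $k$ messages. The task is to fit as many steps as possible into $d$ variables and $N$ constraints.

\medskip\noindent\textbf{Recap of Previous Constructions.}
The planar instance of \cite{AKZ19} is recursive. Each level hides one relevant subinstance among $\poly(s)$ candidates, so each forced pass \emph{multiplies} the number of constraints by $\poly(s)$. Nesting of this kind stops at depth $O(\log N/\log s)$ in any dimension.

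Chakrabarty, Graur, Jiang and Sidford \cite{CGJS22} overcame a different barrier, for parallel submodular minimization, with layers whose sizes \emph{add}. Each layer occupies a few fresh coordinates and has a hidden solution $R$. The next layer enters at a much smaller scale, multiplied by the indicator that the current coordinates equal $R$. It thus depends on the identity of the previous solution, and scale separation forces the layers to be solved in order. A padding term keeps the whole function submodular.

\medskip\noindent\textbf{Ideas Behind our Construction.}
We keep three features of \cite{CGJS22}: small layers, activation by identity, and geometric scales. Their functions have short descriptions, however, and one message could reveal everything. So each of our layers contains a separate group of constraints for \emph{every} value $c$ that the previous layer might take. Only the group of the true value should matter, and its owner does not know which group that is.

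\medskip\noindent\textbf{Obtaining Linearity.}
An LP cannot multiply a constraint by an indicator. Instead we represent $c$ by the point $(c,c^2)$ and use the affine function $\gamma_c(u,v)=v-2cu+c^2$. It vanishes at the point of $c$ and is at least $1$ at the point of any other integer. Adding a large multiple of $\gamma_c$ to the slack of a constraint switches it off unless the previous layer holds $c$. For tables with $b$ entries, one step of the walk becomes
\[
\gamma_{F_j(c)}(u_j,v_j)\le b^2\,\gamma_c(u_{j-1},v_{j-1})\qquad\text{for all }c.
\]
This already gives $\Omega(d)$ passes.

\medskip\noindent\textbf{Many Steps in One Layer.}
For the extra factor $\log N/\log s$, a layer must perform $r$ steps with $O(1)$ variables. We assign to each word of $r$ pointers a point in the plane and a line through it. The point of one word lies above or below the line of another according to the parity of their first difference. One player asks for a point above all lines of words consistent with her tables, and the other asks for a point below all of his. The point of the true word satisfies both, and the line of the true word is imposed from both sides. This tight pair of constraints forces the gate of the next layer.

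\medskip\noindent\textbf{Regression Lower Bound.}
Geometric scales are invisible to a constant-factor approximation. For regression we therefore give all layers the same scale and represent pointers by nearly orthogonal vectors. The false constraints are then violated by a small amount $\delta$, while an inconsistent walk forces a violation of about $1/k$. We need $\delta\approx1/(\kappa k)$, which costs about $\kappa^2k^2$ variables per layer and $\kappa^2k^3$ in total. Since residuals are two-sided, no false pointer may merge with the true one, so we use a reversible walk.

\medskip\noindent\textbf{Limitations and Open Questions.}
Theorems~\ref{thm:lp} and~\ref{thm:few} concern exact feasibility. This is unavoidable for a bound linear in $d$, since an interior point method reaches accuracy $\varepsilon$ in $\tilde O(\sqrt d\log(1/\varepsilon))$ passes and polynomial space \cite{LSZ+23}. For accuracy $1/\poly(d)$, we leave open where the truth lies between $d^{1/3}$ and $\sqrt d$. Our streams are adversarially ordered, and we have not optimized the powers of $d$ and $N$ in the ranges of $s$.

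\subsection{Further Related Work}

\noindent\textbf{Communication Complexity of Linear Programming.}
The total communication needed for LP and for convex set disjointness is studied in \cite{KLMY19,VWW20,BKMS21}. We allow far more communication than those protocols use and bound the number of rounds.

\medskip\noindent\textbf{Graph Streams.}
Polynomial pass lower bounds are known for weighted $s$-$t$ minimum cut in subquadratic space \cite{ACK19}. A graph on $d$ vertices fits in about $d^2$ words, so these say nothing about larger polynomial space.

\medskip\noindent\textbf{Parallel Oracle Lower Bounds.}
A cubic tradeoff between the number of layers and the dimension also appears in \cite{KUW88,N94,CCK21}, and the use of nearly orthogonal hidden directions goes back to \cite{N94}. Those bounds restrict the type of query, whereas a streaming algorithm may compute any function of what it has stored.

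\section{Preliminaries}

Logarithms have base $2$. We identify $\Z_b$ with $\{0,\dots,b-1\}$. A streaming algorithm may use unlimited computation and free random bits. Its output is determined by its final memory state and those bits. It makes at least one pass. An instance can be padded with unused variables and repeated constraints, so it suffices to use at most $d$ variables and at most $N$ constraints.

\medskip\noindent\textbf{Pointer Chasing.}
Let $F_1,\dots,F_k:\Z_b\to\Z_b$ be independent, uniformly random tables. Alice holds those with odd index and Bob those with even index. For $\theta\in\{0,1\}$ define
\[
c_{-1}=c_0=0,\qquad c_j=\theta c_{j-2}+F_j(c_{j-1})\bmod b .
\]
We call the walk \emph{plain} if $\theta=0$ and \emph{reversible} if $\theta=1$.

\begin{lemma}[Pointer chasing]\label{lem:pc}
Let $b$ be even and $b\ge36k^3(s+\log b)$. Suppose the players alternately send $k$ messages of $s$ bits each, with Bob first. For either walk, no function of the messages equals the parity of $c_k$ with probability $2/3$ or more.
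\end{lemma}

This is the standard information-theoretic bound \cite{NW93,Y20}. Since we also need the reversible walk, we prove it in Appendix~\ref{app:pc}.

\begin{corollary}\label{cor:stream}
Let $b,k,s$ be as in Lemma~\ref{lem:pc}. Suppose the tables define an instance in which each constraint is fixed or depends on one player's tables only, and any correct output determines the parity of $c_k$. Then every algorithm with $s$ bits of memory makes more than $k/2$ passes. The condition on $b$ holds for $b=2s^5$ whenever $s\ge36$ and $k\le s$.
\end{corollary}

\begin{proof}
Stream the fixed constraints and Bob's constraints first, then Alice's. By averaging, fix the random bits so that the success probability on random tables is at least $2/3$. The players simulate one pass by sending the memory state twice, so $p\le k/2$ passes contradict Lemma~\ref{lem:pc}. For the last claim, $\log b\le s$ and so $36k^3(s+\log b)\le72s^4\le b$.
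\end{proof}

\section{Our Construction}

This section uses the plain walk. Section~\ref{sec:block} describes one layer, and Section~\ref{sec:family} joins the layers into a program.

\subsection{Main Building Block}\label{sec:block}

\noindent\textbf{Component I: The Gate.}
For $c\in\Z_b$ let $\gamma_c(u,v):=v-2cu+c^2$. This function is affine in $(u,v)$, and
\begin{equation}\label{eq:gate}
\gamma_c(e,e^2)=(c-e)^2\qquad\text{for all }e\in\Z_b.
\end{equation}

\noindent\textbf{Component II: Points and Lines.}
Fix $r\ge1$, and set $B:=11b$ and $K:=B^{2r+2}$. For a word $y\in\Z_b^r$ write $\hat y_i:=B^{r+1-i}y_i$, and define
\[
\xi(y):=\sum_i\hat y_i,\qquad
\pi(y):=2\sum_i(-1)^i\hat y_i,\qquad
\phi(y):=\sum_{i,l}(-1)^{\min(i,l)}\hat y_i\hat y_l .
\]
The \emph{point} of $y$ is $(\xi(y),\phi(y))$, and its \emph{line} is $\lambda_y(x):=\phi(y)+\pi(y)(x-\xi(y))$. The height of the point of $z$ above the line of $y$ is
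\[
D(y,z):=\phi(z)-\lambda_y(\xi(z)).
\]

\begin{lemma}[Properties of main building block]\label{lem:block}
For all $y,z\in\Z_b^r$:
\begin{enumerate}
\item (Boundedness) The coefficients of $\lambda_y$ are integers of absolute value at most $K$, and $|D(y,z)|+b^2\le K$.
\item (Incidence) $D(y,y)=0$.
\item (Alternation) If $y\ne z$ first differ at position $j$, then $(-1)^jD(y,z)\ge b^2$.
\end{enumerate}
\end{lemma}

Because of the geometric weights, $D(y,z)$ is dominated by the single term $(-1)^j(\hat z_j-\hat y_j)^2$. The calculation is in Appendix~\ref{app:block}.

\subsection{The Family of Programs}\label{sec:family}

Let $b$ and $r$ be even, let $\ell\ge1$ and put $k=\ell r$. Layer $j\in\{1,\dots,\ell\}$ handles steps $(j-1)r+1,\dots,jr$ and has four variables $x_j,t_j,u_j,v_j$. There are two more variables, $u_0$ and $v_0$.

Consider a pair $(c,y)\in\Z_b\times\Z_b^r$, and write $y_0:=c$. We say that it is \emph{Alice-consistent} in layer $j$ if
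\[
y_i=F_{(j-1)r+i}(y_{i-1})
\]
for every odd $i\in\{1,\dots,r\}$, and \emph{Bob-consistent} if this holds for every even $i\in\{1,\dots,r\}$. Since $r$ is even, each notion depends only on that player's tables. There are $b^{r/2+1}$ pairs of each kind.

For every layer $j$, the program has the constraints
\begin{align}
t_j&\ge\lambda_y(x_j)+\gamma_{y_r}(u_j,v_j)-K\gamma_c(u_{j-1},v_{j-1})
&&\text{for Alice-consistent }(c,y),\label{eq:A}\\
t_j&\le\lambda_y(x_j)+K\gamma_c(u_{j-1},v_{j-1})
&&\text{for Bob-consistent }(c,y).\label{eq:B}
\end{align}
It also has the fixed constraints
\begin{equation}\label{eq:ends}
\gamma_0(u_0,v_0)\le0,\qquad\gamma_c(u_\ell,v_\ell)\ge1\quad\text{for every odd }c\in\Z_b.
\end{equation}

\subsubsection{Properties of Our Construction}

\begin{lemma}[Properties of our construction]\label{lem:family}
The program \eqref{eq:A}--\eqref{eq:ends} has the following properties.
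\begin{enumerate}
\item (Size) It has $4\ell+2$ variables and at most $(2\ell+1)b^{r/2+1}$ constraints. Its coefficients are integers of absolute value at most $B^{2r+4}$.
\item (Completeness) It is feasible if $c_k$ is even.
\item (Soundness) It is infeasible if $c_k$ is odd.
\end{enumerate}
\end{lemma}

\begin{proof}
The counts are immediate, and by Lemma~\ref{lem:block} each coefficient is at most $3Kb^2\le B^{2r+4}$ in absolute value. For the other two properties, let $e_j:=c_{jr}$ be the pointer leaving layer $j$, and let $z^j:=(c_{(j-1)r+1},\dots,c_{jr})$. The pair $(e_{j-1},z^j)$ is consistent for both players.

\smallskip\noindent\textbf{Completeness.}
Set $(u_j,v_j)=(e_j,e_j^2)$ and $(x_j,t_j)=(\xi(z^j),\phi(z^j))$. Since $e_0=0$ and $e_\ell$ is even, \eqref{eq:ends} follows from \eqref{eq:gate}. Constraints \eqref{eq:A} and \eqref{eq:B} become, respectively,
\[
D(y,z^j)\ge(y_r-e_j)^2-K(c-e_{j-1})^2
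\qquad\text{and}\qquad
D(y,z^j)\le K(c-e_{j-1})^2 .
\]
If $c\ne e_{j-1}$, both hold by boundedness. If $c=e_{j-1}$ and $y=z^j$, both hold with equality.

Now let $c=e_{j-1}$ and $y\ne z^j$. If $(c,y)$ is Alice-consistent, then each odd position of $y$ and of $z^j$ is obtained from the preceding symbol by the same table. Their first difference is therefore at an even position, and alternation gives $D(y,z^j)\ge b^2\ge(y_r-e_j)^2$. If $(c,y)$ is Bob-consistent, the first difference is at an odd position, and $D(y,z^j)<0$.

\smallskip\noindent\textbf{Soundness.}
Take any feasible point. Constraints \eqref{eq:A} and \eqref{eq:B} for the pair $(e_{j-1},z^j)$ together give
\[
\gamma_{e_j}(u_j,v_j)\le2K\,\gamma_{e_{j-1}}(u_{j-1},v_{j-1}).
\]
Starting from $\gamma_0(u_0,v_0)\le0$, induction yields $\gamma_{e_\ell}(u_\ell,v_\ell)\le0$. If $e_\ell=c_k$ is odd, this contradicts \eqref{eq:ends}.
\end{proof}

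\section{Lower Bounds}

Section~\ref{sec:lp} proves the bounds for exact feasibility, and Section~\ref{sec:reg} proves the bound for regression.

\subsection{Lower Bound for Linear Programming}\label{sec:lp}

We begin with the large-space regime, where the gate alone suffices.

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Let $k=\lfloor d/2\rfloor-1$, and let $b$ be the largest even integer not exceeding $N/d$. Then
\[
36k^3(s+\log b)\le9d^3s\le N/(2d)\le b .
\]
For the plain walk, take variables $u_j,v_j$ for $0\le j\le k$. Impose \eqref{eq:ends} with $\ell=k$, together with
\[
\gamma_{F_j(c)}(u_j,v_j)\le b^2\gamma_c(u_{j-1},v_{j-1})
\qquad\text{for }1\le j\le k\text{ and }c\in\Z_b .
\]
There are at most $d$ variables and at most $(k+1)b\le N$ constraints, with coefficients at most $b^4\le N^4$ in absolute value.

If $c_k$ is even, the point $(u_j,v_j)=(c_j,c_j^2)$ is feasible. Indeed, the displayed constraint reads $0\le0$ when $c=c_{j-1}$, and otherwise its right side is at least $b^2$ while its left side is smaller. Conversely, at any feasible point the constraints with $c=c_{j-1}$ give $\gamma_{c_j}(u_j,v_j)\le0$ by induction, so $c_k$ is even. By Corollary~\ref{cor:stream}, the number $p$ of passes satisfies $2p\ge k+1\ge(d-1)/2$.
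\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Let $\tau:=\log N/\log s$. If $\tau<26$, Theorem~\ref{thm:few} gives at least $(d-1)/4\ge d\tau/130$ passes.

Assume $\tau\ge26$, so that $s\ge d\log N\ge36$. Choose $b=2s^5$ and $\ell=\lfloor(d-2)/4\rfloor\ge d/9$. Let $r$ be the largest even integer with $3r+7\le\tau$. Then $r\ge(\tau-13)/3\ge\tau/6$, and $k=\ell r$ satisfies
\[
d\tau/54\le k\le d\log N\le s .
\]
Both $b$ and $B=11b$ are at most $s^6$. The program of Lemma~\ref{lem:family} therefore has at most $d$ variables and at most $d\,b^{r/2+1}\le s^{3r+7}\le N$ constraints, and its coefficients are bounded by $s^{12r+24}\le N^4$. Its feasibility determines the parity of $c_k$. By Corollary~\ref{cor:stream}, more than $k/2\ge d\tau/108$ passes are needed.
\end{proof}

\subsection{Lower Bound for Regression}\label{sec:reg}

We now use the reversible walk. Its \emph{state} after $j$ steps is $\sigma_j:=(c_{j-1},c_j)\in\Z_b^2$. We have $\sigma_j=P_j(\sigma_{j-1})$, where
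\[
P_j(c',c):=(c,\;c'+F_j(c))
\]
is a permutation of $\Z_b^2$, a Feistel step, known to the owner of $F_j$. Call a state \emph{odd} if its second coordinate is odd.

For $0<\delta<1$ and $h=\lceil8\delta^{-2}\log b\rceil$, fix vectors $w_\sigma\in\{-1,1\}^h$, one for each state, with
\begin{equation}\label{eq:code}
|\ip{w_\sigma}{w_{\sigma'}}|\le\delta h\qquad\text{whenever }\sigma\ne\sigma'.
\end{equation}
They exist because, by Hoeffding's inequality and a union bound, random vectors violate \eqref{eq:code} with probability at most $b^4e^{-\delta^2h/2}<1$.

The regression instance has variables $x^0,\dots,x^k\in\R^h$. Its rows have the following residuals:
\begin{align}
&1-\ip{w_{\sigma_0}}{x^0},\label{eq:start}\\
&\ip{w_\sigma}{x^{j-1}}-\ip{w_{P_j(\sigma)}}{x^j}
&&\text{for }1\le j\le k\text{ and }\sigma\in\Z_b^2,\label{eq:link}\\
&\ip{w_\sigma}{x^k}&&\text{for every odd state }\sigma.\label{eq:finish}
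\end{align}
All entries lie in $\{-1,0,1\}$, and there are at most $(k+1)b^2$ rows.

\begin{lemma}\label{lem:gap}
If $c_k$ is even, then $\OPT\le2\delta$. If $c_k$ is odd, then $\OPT\ge1/(k+2)$.
\end{lemma}

\begin{proof}
Suppose $c_k$ is even, and take $x^j=w_{\sigma_j}/h$. Residual \eqref{eq:start} vanishes, and so does \eqref{eq:link} for $\sigma=\sigma_{j-1}$. If $\sigma\ne\sigma_{j-1}$, then $P_j(\sigma)\ne\sigma_j$ because $P_j$ is injective, so \eqref{eq:code} bounds both terms of \eqref{eq:link} by $\delta$. No odd state equals $\sigma_k$, so each residual \eqref{eq:finish} is at most $\delta$ in absolute value.

Suppose $c_k$ is odd. Add \eqref{eq:start}, the $k$ residuals \eqref{eq:link} with $\sigma=\sigma_{j-1}$, and \eqref{eq:finish} with $\sigma=\sigma_k$. The sum telescopes to $1$ at every point, so one of these $k+2$ residuals is at least $1/(k+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
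Let $q=\lfloor(d/(864\kappa^2\log s))^{1/3}\rfloor$. If $q\le3$, one pass is already the claimed bound up to a constant. Otherwise $s\ge d\ge864$, and we set
\[
k=q-2,\qquad b=2s^5,\qquad\delta=1/(4\kappa q).
\]
Then $h\le9\cdot16\kappa^2q^2\cdot6\log s=864\kappa^2q^2\log s$. So the instance has $(k+1)h\le d$ variables and at most $4s^{11}\le N$ rows, and $k\le s$.

By Lemma~\ref{lem:gap}, a $\kappa$-approximation is at most $2\kappa\delta=1/(2q)$ when $c_k$ is even and at least $1/q$ when $c_k$ is odd. Corollary~\ref{cor:stream} gives more than $k/2\ge q/4$ passes.
\end{proof}

\begin{remark}
The same bound holds if the algorithm returns an approximate minimizer in place of a value. Two further one-bit messages let the players test whether any residual at that point has absolute value at least $1/q$.
\end{remark}

\section{A Matching Algorithm for Regression}

We prove Theorem~\ref{thm:alg}. The first stage is a two-pass form of the coreset of \cite{WY22}. The second is width reduction \cite{CKM+11,CMMP13}, with the coreset in the role that Lewis weights play in \cite{JLS22}. We may assume $2\le d\le N$ and $\kappa\le12\sqrt d$. Put
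\[
\eta=\frac{\kappa}{12},\qquad
m=\lceil12d\log N\rceil,\qquad
\rho=\big\lceil17(m\eta)^{1/3}\sqrt{\log N}\big\rceil,\qquad
T=\Big\lceil\frac{\rho\log N}{\eta}\Big\rceil .
\]

\noindent\textbf{The coreset.}
In the first pass, collect a basis $C$ of the row space $U$ of $A$. Regard $H=\sum_{l\in C}a_la_l^\top$ as an invertible operator on $U$. In the second pass, add row $i$ to $C$ and update $H$ whenever $a_i^\top H^{-1}a_i>1$.

Each addition at least doubles $\det H$. Initially $\det H\ge1$, since it is the Gram determinant of independent integer vectors. At all times $\operatorname{tr}H\le N^{11}$, so $\det H\le N^{11d}$. Hence $|C|\le m$. At the end every row satisfies $a_i^\top H^{-1}a_i\le1$, which gives
\begin{equation}\label{eq:core}
\ip{a_i}{u}^2\le\sum_{l\in C}\ip{a_l}{u}^2\qquad\text{for all $i$ and all }u\in\R^d.
\end{equation}
This remains true if more rows are added to $C$, which we treat as a multiset.

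\medskip\noindent\textbf{The iteration.}
Suppose we are given $\mu>0$ with $\OPT\le\mu$, and write $f_i(x)=(\ip{a_i}{x}-\beta_i)/\mu$. We maintain a list of \emph{accepted} points, initially empty. Define
\[
L_i=\frac1\rho\sum_{x\text{ accepted}}|f_i(x)|,\qquad
\omega_i=2^{\lfloor L_i\rfloor},\qquad W=\sum_i\omega_i,
\]
\[
E(x)=\sum_i\omega_if_i(x)^2+\frac Wm\sum_{l\in C}f_l(x)^2,\qquad E^*=\min_xE(x).
\]
Each iteration computes the minimum-norm minimizer $x$ of $E$. If some row has $|f_i(x)|>\rho$, we add one such row to $C$ and call the iteration a \emph{boost}. Otherwise we accept $x$. After $T$ acceptances we return the average $\bar x$ of the accepted points.

\begin{lemma}\label{lem:iter}
There are at most $12\log N+(m/\eta^2)^{1/3}$ boosts, and $\|A\bar x-\beta\|_\infty\le(\eta+5)\mu$.
\end{lemma}

\begin{proof}
Consider the iterations that begin with fewer than $m$ boosts made. In these $|C|\le2m$, and evaluating $E$ at an optimal point shows $E^*\le3W$.

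Let $\Phi=\sum_i2^{L_i}$, which starts at $N$. Since $2^t\le1+t$ on $[0,1]$, accepting $x$ increases $\Phi$ by at most
\[
\frac2\rho\sum_i\omega_i|f_i(x)|\le\frac2\rho\sqrt{WE^*}\le\frac{2\sqrt3}{\rho}\,\Phi .
\]
As $2\sqrt3\log e<5$, we always have
\begin{equation}\label{eq:phi}
\log\Phi\le\log N+5T/\rho\le11\log N .
\end{equation}
In particular $N\le W\le N^{11}$, so $\lfloor\log W\rfloor$ takes at most $12\log N$ values.

Neither $W$ nor $E^*$ ever decreases. Suppose row $i$ is boosted at the minimizer $x$. For $u\in\R^d$ let $t=\ip{a_i}{u}/\mu$. By \eqref{eq:core}, the old objective satisfies $E(x+u)\ge E^*+\frac Wmt^2$. The new objective at $x+u$ is therefore at least
\[
E^*+\frac Wm\big(t^2+(f_i(x)+t)^2\big)\ge E^*+\frac{W\rho^2}{2m}.
\]
While $W\in[2^n,2^{n+1})$, we have $E^*<6\cdot2^n$, and each boost raises $E^*$ by at least $2^n\rho^2/(2m)$. So there are at most $1+12m/\rho^2$ boosts for each $n$. Their total number is at most
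\[
12\log N\Big(1+\frac{12m}{\rho^2}\Big)<12\log N+\frac12\Big(\frac m{\eta^2}\Big)^{1/3}\le m .
\]
Thus the iterations considered make up the whole execution. Finally, convexity and \eqref{eq:phi} give $|f_i(\bar x)|\le\rho L_i/T\le\rho\log N/T+5\le\eta+5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
If $\OPT=0$, every minimizer of $E$ is an exact solution. Otherwise $N^{-O(d)}\le\OPT\le N^4$ by Cramer's rule. Run the iteration in parallel for all $O(d\log N)$ powers of two $\mu$ needed to cover this range, abandoning any run that exceeds the boost bound of Lemma~\ref{lem:iter}. One last pass evaluates the candidates and selects the best. Some guess has $\OPT\le\mu<2\OPT$, and it achieves the factor $2(\eta+5)\le\kappa$.

An iteration takes two passes, one to form the normal equations and one to examine the residuals. The weight $\omega_i$ is recomputed from row $i$ and the stored accepted points. The number of passes is therefore
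\[
O\big(T+\log N+(m/\eta^2)^{1/3}\big)=O\big((1+(d/\kappa^2)^{1/3})\log^2N\big).
\]
In every run the weights are integers at most $2^T$. Hence the normal equations, their solutions and the sums $L_i$ are rationals with $\poly(d,\log N)$ bits, and we store only $\poly(d,\log N)$ of them.
\end{proof}

\appendix

\section{Proof of Properties of Main Building Block}\label{app:block}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Since $b/(B-1)\le1/10$, for every $0\le j\le r$ we have
\begin{equation}\label{eq:tail}
\sum_{i>j}bB^{r+1-i}\le B^{r+1-j}/10 .
\end{equation}

\noindent\textbf{Property 1: Boundedness.}
Taking $j=0$ gives $0\le\xi\le\sqrt K/10$, $|\pi|\le\sqrt K/5$ and $|\phi|\le K/100$. This bounds the coefficients of $\lambda_y$, which are clearly integers, and gives $|D|\le K/25$. Also $b^2\le K/121$.

\smallskip\noindent\textbf{Property 2: Incidence.}
By definition, $\lambda_y(\xi(y))=\phi(y)$.

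\smallskip\noindent\textbf{Property 3: Alternation.}
Let $\Delta_i=\hat z_i-\hat y_i$. Expanding the quadratic form $\phi$ gives
\[
D(y,z)=\sum_{i,l}(-1)^{\min(i,l)}\Delta_i\Delta_l
+2\sum_{l<i}\big((-1)^l-(-1)^i\big)\hat y_i\Delta_l ,
\]
because the terms $\hat y_i\Delta_l$ with $l\ge i$ cancel against $\pi(y)(\xi(z)-\xi(y))$.

Here $\Delta_l=0$ for $l<j$, and $|\Delta_j|\ge B^{r+1-j}\ge B$. By \eqref{eq:tail}, both $\sum_{i>j}|\Delta_i|$ and $\sum_{i>j}\hat y_i$ are at most $|\Delta_j|/10$. So the first sum differs from $(-1)^j\Delta_j^2$ by at most $(0.2+0.01)\Delta_j^2$. The second sum involves only $l\ge j$ and $i>j$, so it contributes at most $4\cdot0.1\cdot1.1\,\Delta_j^2=0.44\Delta_j^2$ in absolute value. Therefore
\[
(-1)^jD(y,z)\ge0.35\Delta_j^2\ge0.35B^2\ge b^2.\qedhere
\]
\end{proof}

\section{Proof of the Pointer Chasing Bound}\label{app:pc}

\begin{proof}[Proof of Lemma~\ref{lem:pc}]
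By averaging, we may take the protocol to be deterministic. Its $j$-th message $M_j$ is sent by the player who does not own $F_j$. Define
\[
\Pi_1=(M_1),\qquad\Pi_j=(\Pi_{j-1},M_j,c_{j-1})\quad\text{for }j\ge2 .
\]
Each entry is a function of the earlier entries and of one player's tables. Hence, conditioned on any $\Pi_j$, the two players' inputs are independent.

Write $\|X\mid\Pi\|$ for the total variation distance between the conditional law of $X$ given $\Pi$ and the uniform law on $\Z_b$. Let $\varepsilon_j=\E\|c_j\mid\Pi_j\|$. Since $M_1$ is independent of $F_1$, we have $\varepsilon_1=0$.

Fix $j\ge2$. Given $\Pi_{j-1}$, both $M_j$ and $c_{j-1}$ are functions of the tables of the player who does not own $F_j$. So $F_j$ has the same conditional law given $\Pi_j$ as given $\Pi_{j-1}$. Moreover, $\Pi_j$ determines $c_{j-2}$ and $c_{j-1}$, and a shift by $\theta c_{j-2}$ preserves distance from the uniform law. With $g(\Pi_{j-1},c):=\|F_j(c)\mid\Pi_{j-1}\|\in[0,1]$, it follows that
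\[
\varepsilon_j=\E\,g(\Pi_{j-1},c_{j-1})
\le\varepsilon_{j-1}+\frac1b\sum_{c\in\Z_b}\E\,g(\Pi_{j-1},c).
\]
The inequality replaces the conditional law of $c_{j-1}$ by the uniform law.

The entries $F_j(c)$ are independent and uniform, so in bits
\[
\sum_cI(F_j(c);\Pi_{j-1})\le I(F_j;\Pi_{j-1})\le k(s+\log b).
\]
By the inequalities of Pinsker and Jensen,
\[
\frac1b\sum_c\E\,g(\Pi_{j-1},c)\le\sqrt{\frac{\ln2}{2}\cdot\frac{k(s+\log b)}{b}}<\frac1{6k}.
\]
Thus $\varepsilon_k<1/6$. The output is a function of $\Pi_k$ and $b$ is even, so the output equals the parity of $c_k$ with probability at most $1/2+\varepsilon_k<2/3$.
\end{proof}

\end{document}
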